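\documentclass{amsproc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\sumf}{\sideset{}{^\flat}\sum}
\newcommand{\sym}{\mathrm{sym}^2}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\ff}{\mathfrak f}

\title{The Second Moment of Symmetric Square $L$-Functions of Prime Level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F67, 11F72, 11L40}
\keywords{symmetric square $L$-functions, Zagier's $L$-functions, quadratic large sieve}

\begin{document}

\begin{abstract}
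Let $H^\star_k(q)$ be the set of newforms of prime level $q$, fixed even weight $k\ge4$ and trivial nebentypus. We prove, unconditionally and for every large $q$, that the harmonic second moment of $L(1/2,\sym f)$ over $H_k^\star(q)$ is asymptotic to $\frac13(\log q)^3$. Iwaniec and Michel proved the bound $O(q^\varepsilon)$ in 2001. The main tools are an exact formula for twisted moments in terms of Zagier's $L$-functions, a positivity argument in an auxiliary family, and a large sieve for characters whose squares have small conductor.
\end{abstract}
\maketitle

\section{Introduction}

Let $q$ be a prime, and let $H_k^\star(q)$ be the set of normalized newforms of level $q$, even weight $k$ and trivial nebentypus. For $f\in H_k^\star(q)$ with Hecke eigenvalues $\lambda_f(n)$, the function
\[
L(s,\sym f)=\zeta^{(q)}(2s)\sum_{n\ge1}\frac{\lambda_f(n^2)}{n^s}
\]
is entire, with conductor $q^2$ and root number $1$. Here $\zeta^{(q)}$ is the zeta function without its Euler factors at the primes dividing $q$. We use the harmonic weights
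\[
\omega_f=\frac{\Gamma(k-1)}{(4\pi)^{k-1}\langle f,f\rangle}=\frac{2\pi^2}{(k-1)\,q\,L(1,\sym f)} .
\]

The first moment of the central values is $\log q+O(1)$; see \cite{Ba} for finer results. For the second moment, Iwaniec and Michel \cite{IM} proved that
\begin{equation}\label{IM}
\sum_{f\in H_k^\star(q)}\omega_fL(\tfrac12,\sym f)^2\ll q^\varepsilon .
\end{equation}
The recipe of \cite{CFKRS} predicts that this sum is asymptotic to $\frac13(\log q)^3$. Blomer \cite{Bl} obtained an asymptotic formula for forms with real primitive nebentypus, where the conductor is only $q$. In the weight aspect, Khan \cite{Kh} and Balkanova and Frolenkov \cite{BF2} obtained asymptotic formulas after an extra average over the weight. For the family in \eqref{IM} the problem has remained open, as recorded recently in \cite[\S1]{Liu}.

\subsection*{Main results}

\begin{thm}\label{main}
Let $k\ge4$ be even. For every prime $q$,
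\[
\sum_{f\in H_k^\star(q)}\omega_fL(\tfrac12,\sym f)^2=\frac13(\log q)^3+O_k\big((\log q)^{3-1/40}\big).
\]
\end{thm}

The Petersson formula and Poisson summation turn the off-diagonal terms into Zagier's $L$-functions, and then into a second moment of $L(s,\chi_d)$ over the fundamental discriminants $d$ divisible by $q$. The critical part is
\begin{equation}\label{bad}
\sum_{-q^2\le d<0,\ q\mid d}\frac{L(\frac12,\chi_d)^2}{\sqrt{|d|}}\log^4\frac{q^2}{|d|}.
\end{equation}
A cuspidal analogue of this sum occurs in the work of Nelson \cite{Ne}. The sharp quadratic large sieve of Jiang, Lau and Tang \cite{JLT} bounds \eqref{bad} by about $(\log q)^5$. Sieve arguments reduce this to about $(\log q)^3$, which is still the size of the main term.

To go further we pass to an auxiliary family with quadratic nebentypus, in which essentially the same sum occurs with a \emph{negative} sign. Twisting by the $p$-th coefficient of the adjoint $L$-function multiplies the diagonal by about $2/\sqrt p$, but multiplies this sum by about $4/\sqrt p$. So if \eqref{bad} were large, a resonator in the sense of Soundararajan \cite{So} would make a non-negative moment negative.

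The twists also produce many non-real Dirichlet characters. We control these by the following inequality, whose first term contains no power of $D$. The symbol $\sum^\flat$ denotes a sum over odd squarefree positive integers.

\begin{thm}\label{sieve}
Let $X\ge100$, $J\ge1$ and $D\ge\log X$. For $1\le K\le X$, let $\Xi(K)$ be the set of primitive characters $\xi$ of odd squarefree conductor at most $K$ such that the conductor of $\xi^2$ is at most $D$ and has at most $J$ prime factors. Then for all $N\ge1$ and all integers $j\ge1$,
\[
\sum_{\xi\in\Xi(K)}\Big|\sumf_{n\le N}a_n\xi(n)\Big|^2\le E^j\big(N+D^{10j}K^{1+1/j}\big)\sumf_{n\le N}|a_n|^2,
\]
where $E=\exp(C_0\sqrt{\log X}+C_0J\log\log X)$ and $C_0$ is an absolute constant.
\end{thm}

We do not obtain the lower order terms of the moment, and we do not remove the harmonic weights. The weight $k=2$ is excluded because the transform in Lemma \ref{arch} then decays too slowly.

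\section{Preliminaries}

\subsection{Notation}
The weight $k\ge4$ is fixed and $q$ is large. Put $\cL=\log q$ and $\ell=\log\log q$. The letter $C$ denotes a constant that may vary, and $n\sim N$ means $N\le n<2N$. The letter $d$ always denotes a fundamental discriminant divisible by $q$. We write $\omega(n)$ for the number of prime factors of $n$, and $\sigma_s(n)=\sum_{h\mid n}h^s$. In \S\S2.4, 2.5, 3 and 4, the variables $\alpha,\beta,v$ determine
\[
\gamma=\alpha+\beta,\qquad s=\tfrac12+\alpha,\qquad z_1=\tfrac12(1+\beta-\alpha+v),\qquad z_2=\tfrac12(1+\beta-\alpha-v).
\]
The \emph{centre} is the point $\alpha=\beta=v=0$. The \emph{lines $(\sigma)$} are $\re\alpha=\re\beta=\sigma$, $\re v=0$.

\subsection{The Petersson formula}
Let $\chi$ be a real even character modulo $N$. Take an orthonormal basis of $S_k(N,\chi)$ consisting of eigenforms of the $T_n$ with $(n,N)=1$, with normalized eigenvalues $\lambda_f(n)$. Let $\rho_f(n)$ be the $n$-th Fourier coefficient times $(\Gamma(k-1)/(4\pi n)^{k-1})^{1/2}$. Then \cite[Proposition 14.5]{IK}
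\begin{equation}\label{Pet}
\sum_f\overline{\rho_f(m)}\rho_f(n)=\one_{m=n}+2\pi i^{-k}\sum_{N\mid c}\frac{S_\chi(m,n;c)}cJ_{k-1}\Big(\frac{4\pi\sqrt{mn}}c\Big),
\end{equation}
where $S_\chi(m,n;c)=\sum_{x\bar x\equiv1\,(c)}\chi(x)e((mx+n\bar x)/c)$. We use the weights
\[
V(m)=\frac1{2\pi i}\int_{(1)}\Big(\frac Mm\Big)^\alpha G(\alpha)\frac{d\alpha}{\alpha^2},\qquad 1\le M\le q,
\]
with $G(\alpha)=e^{\alpha^2}$ or $G=G_0$, where
\[
G_0(\alpha)=\alpha\,\zeta^{(q)}(1+2\alpha)\frac{L_\infty(\frac12+\alpha)}{L_\infty(\frac12)}e^{\alpha^2},\quad
L_\infty(s)=\pi^{-\frac{3s}2}\Gamma(\tfrac{s+1}2)\Gamma(\tfrac{s+k-1}2)\Gamma(\tfrac{s+k}2).
\]
For $M=q$ and $G=G_0$ the functional equation gives
\begin{equation}\label{AFE}
L(\tfrac12,\sym f)=2\sum_m\frac{\lambda_f(m^2)}{\sqrt m}V(m),\qquad f\in H_k^\star(q).
\end{equation}
In this case $V(m)=\frac12\log(q/m)+O(1)$ for $m\le q$, and $V$ decays rapidly for $m>q$.

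\subsection{Zagier's $L$-functions}
Let $\varrho(c,\Delta)$ count the $a\bmod 2c$ with $a^2\equiv\Delta\pmod{4c}$. For $\Delta\equiv0,1\pmod4$ put
\[
\tau_c(\Delta)=\sum_{b\mid c}\mu(c/b)\varrho(b,\Delta),\qquad F_p(\Delta)=\sum_{i\ge0}\tau_{p^i}(\Delta)p^{-is}.
\]
Zagier's $L$-function is $\zeta(2s)\prod_pF_p(\Delta)$. For odd $p$ and $\Delta=p^\nu\Delta'$ with $p\nmid\Delta'$, counting square roots gives
\begin{equation}\label{Fp}
\begin{split}
F_p(\Delta)&=F^+(\nu)+\one_{2\mid\nu}\Big(\frac{\Delta'}p\Big)p^{\nu/2-(\nu+1)s},\\
F^+(\nu)&=1+\Big(1-\frac1p\Big)\sum_{1\le b\le\nu/2}p^{b(1-2s)}-\one_{2\nmid\nu}\,p^{(\nu-1)/2-(\nu+1)s}.
\end{split}
\end{equation}
If $\Delta=\Delta_0l^2$ with $\Delta_0$ fundamental or $1$, and $2^a\Vert l$, then \cite[Proposition 3]{Za} gives
\begin{equation}\label{F2}
F_2(\Delta)=\frac{1-2^{-2s}}{1-\chi_{\Delta_0}(2)2^{-s}}\sum_{b\mid2^a}\frac{\mu(b)\chi_{\Delta_0}(b)}{b^s}\sigma_{1-2s}(2^a/b).
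\end{equation}
Finally, $\tau_c(0)=\varphi(l)$ if $c=l^2$, and $\tau_c(0)=0$ otherwise.

From now on $Q=1$ or $Q=p_1p_2$, where $p_1,p_2\equiv3\pmod4$ are distinct primes different from $q$, and $\chi=(\frac\cdot Q)$. The case $Q=1$ of the next lemma is in \cite[Lemma 4.1]{BF1}; see also \cite[Lemma 2.4]{PQ}, where the moduli are subject to local conditions.

\begin{lemma}\label{charsum}
Let $Q^2\mid c$, $A=t+2n$ and $B=t-2n$. Then
\[
\frac1c\sum_{m\bmod c}\chi(mn)S_\chi(m^2,n^2;c)e\Big(\frac{mt}c\Big)=\tau_c(AB)\prod_{p\mid Q}(\one_{p\mid A}-\one_{p\mid B}).
\]
\end{lemma}

\begin{proof}
Open the Kloosterman sum and replace $m$ by $m\bar x$. The $x$-sum becomes the Ramanujan sum modulo $c$ at $m^2+tm+n^2$, so the left side is multiplicative in $c$. Its factor at $p^i\Vert c$ is $\varrho'(p^i)-\varrho'(p^{i-1})$. Here $\varrho'$ counts the roots of $m^2+tm+n^2$, with weight $(\frac{mn}p)$ if $p\mid Q$.

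Let $p\mid Q$, so that $i\ge2$. The factor vanishes if $p\mid n$, and by Hensel's lemma it vanishes if $p\nmid AB$. Otherwise $p$ divides exactly one of $A,B$. Then every root satisfies $m\equiv n$ or $m\equiv-n\pmod p$ respectively, so the weight is $1$ or $-1$.
\end{proof}

\subsection{A Bessel transform}
For $\re s>1/2$ and $\epsilon\in\{0,1\}$ put
\begin{align*}
\Phi_s(\lambda)&=\int_{\mathbb R}|y|^{-s}J_{k-1}(4\pi|y|)e(-\lambda y)\,dy,\\
H_\epsilon&=2\pi i^{-k}\int_{\mathbb R}\Phi_s(\lambda)|\lambda+2|^{z_1-1}|\lambda-2|^{z_2-1}\operatorname{sgn}(\lambda^2-4)^\epsilon\,d\lambda .
\end{align*}

\begin{lemma}\label{arch}
The function $H_\epsilon$ continues holomorphically to the region where $s,z_1,z_2$ have real parts in $[\frac25,\frac54]$, and there
\[
H_\epsilon\ll e^{C|\alpha|+C|\beta|}(1+|v|)^{\re(s+z_1+z_2)-5}.
\]
At the centre, $H_0=0$ and $H_1>0$.
\end{lemma}

\begin{proof}
For $\im w>0$, Poisson's integral for $J_{k-1}$ gives
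\[
g_s(w):=\int_0^\infty\frac{J_{k-1}(x)}{x^s}e^{iwx}dx=c_k\Gamma(k-s)\int_{-1}^1(1-\xi^2)^{k-\frac32}\big(-i(w-\xi)\big)^{s-k}d\xi
\]
with $c_k>0$. Also $\Phi_s(\lambda)=(4\pi)^{s-1}(g_s(\lambda/2)+g_s(-\lambda/2))$. Move the $\xi$-path to the lower unit semicircle. This shows that $\Phi_s$ is analytic away from $\pm2$, with $j$-th derivative $O_j(e^{C|s|}|\lambda\mp2|^{-j-1/5})$ near $\pm2$. Near infinity it is $|\lambda|^{s-k}$ times an analytic function of $\lambda^{-2}$.

In the variable $x=\log|(\lambda+2)/(\lambda-2)|$, each of the ranges $|\lambda|<2$ and $|\lambda|>2$ gives a constant multiple of $\int\Phi_s(\lambda)|\lambda^2-4|^{(z_1+z_2)/2}e^{vx/2}dx$. We regard this as a Fourier integral in $\im v$. The amplitude and its derivatives decay exponentially. Its only singularity is a factor $|x|^{k-s-z_1-z_2}$ at $x=0$ in the second range. Since $k\ge4$, the bound follows.

Now write $g=g_{1/2}$. We have $g(-w)=\overline{g(w)}$ for real $w$, and $i^{-k}e^{i\pi/4}g(w)>0$ for $w>1$. Cauchy's theorem for $g(w)/\sqrt{w^2-1}$ in the upper half-plane gives
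\[
\int_{-1}^1\frac{\re g(w)}{\sqrt{1-w^2}}dw=2\int_1^\infty\frac{\im g(w)}{\sqrt{w^2-1}}dw=-\int_{|w|>1}\frac{\re g(w)}{\sqrt{w^2-1}}dw .
\]
Thus the two ranges cancel in $H_0$, and give equal positive contributions to $H_1$.
\end{proof}

\subsection{Local integrals}
Let $r$ be odd, squarefree and coprime to $qQ$. For $A,B\in\mathbb Z_p$ define
\[
f_p(A,B)=\begin{cases}
\one_{A\equiv B\,(4)}F_2(AB),&p=2,\\
F_q(AB)-1,&p=q,\\
(\one_{p\mid A}-\one_{p\mid B})(F_p(AB)-1),&p\mid Q,\\
\big(p^{-1/2-\beta}+(1+p^{1/2+\beta})\one_{A\equiv B\,(p)}\big)F_p(AB),&p\mid r,\\
F_p(AB),&\text{otherwise}.
\end{cases}
\]
Let $\eta$ be a primitive Dirichlet character of conductor $\ff$, with idelic components $\eta_p$, so that $\eta_p(p)=\eta(p)$ for $p\nmid\ff$. Give $\mathbb Z_p^\times$ measure $1$ and put
\[
I_p(\eta)=\iint f_p(A,B)\eta_p(A/B)|A|_p^{z_1}|B|_p^{z_2}\,d^\times\!A\,d^\times\!B .
\]
The function $f_p$ is unchanged when $A$ is multiplied by the square of a unit (if $p\nmid r$) or by an element of $1+p\mathbb Z_p$ (if $p\mid r$). So $\prod_pI_p(\eta)=0$ unless the conductor of $\eta^2$ divides $r$. If this holds and $q\mid\ff$, we call $\eta$ \emph{admissible}. Regarding $\eta^2$ as primitive, we then define $E_p$, prime by prime, by
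\begin{equation}\label{Euler}
\prod_pI_p(\eta)=\frac{L(z_1,\eta)L(z_2,\bar\eta)}{\ff^{s}}\zeta(1+\gamma)L(1+\gamma+v,\eta^2)L(1+\gamma-v,\bar\eta^2)\prod_pE_p .
\end{equation}

\begin{lemma}\label{local}
Let $\eta$ be admissible.

{\rm(i)} If $p\nmid rQ$, then $E_p$ is holomorphic and equal to $1+O(p^{-5/4})$ when $s,z_1,z_2$ have real parts at least $0.49$. If $\eta$ is real, then $E_p>0$ at the centre.

{\rm(ii)} If $p\mid Q$, then on the lines $(\sigma)$, $0<\sigma\le\frac34$,
\[
E_p=p^{-1-\gamma}\big(\eta^2(p)p^{-v}-\bar\eta^2(p)p^v\big)+O(p^{-3/2}).
\]

{\rm(iii)} If $p\mid r$, then on the same lines $E_p\ll p^{2\sigma}$ for $p\mid\ff$, while for $p\nmid\ff$
\[
E_p=p^{-1/2}(p^\alpha+p^{-\alpha}+p^\beta+p^{-\beta})+O(p^{\sigma-1}).
\]
\end{lemma}

\begin{proof}
Let $p\nmid2rQ$, and let $\nu_1,\nu_2$ be the valuations of $A,B$. By \eqref{Fp},
\begin{align*}
I_p&=\sum_{\nu_1,\nu_2\ge0}F^+(\nu_1+\nu_2)\,\eta(p)^{\nu_1-\nu_2}p^{-\nu_1z_1-\nu_2z_2}&&(p\nmid\ff),\\
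I_p&=p^{-s}\sum_{a\ge0}p^{a(1-2s)}\sum_{\nu_1+\nu_2=2a}\eta^2(p)^{\nu_1-a}p^{-\nu_1z_1-\nu_2z_2}&&(p\mid\ff).
\end{align*}
The second formula includes $p=q$. Comparing the terms with $\nu_1+\nu_2\le2$ with \eqref{Euler} gives the estimate in (i). For $p=2$ it follows from \eqref{F2}.

Let $\eta$ be real, and evaluate at the centre. The second series has positive terms. With $x=p^{-1/2}$, the first sums to $((1+\eta(p)x+x^2)^2+x^2)/(1-x^2)^2>0$. For $p=2$, \eqref{F2} reads $2F_2=a+(1-\chi_{\Delta_0}(2)/\sqrt2)^{-1}$. The map $(A,B)\mapsto AB$ takes $\one_{A\equiv B\,(4)}d^\times\!A\,d^\times\!B$ to a measure with density $1$ on $1+4\mathbb Z_2$ and on $4\mathbb Z_2^\times$, and density $\nu-3$ on $2^\nu\mathbb Z_2^\times$ for $\nu\ge3$. Summing over $a$ in each square class, we find
\[
8I_2=13+3\sqrt2+(13-3\sqrt2)\eta_2(5)+(1+\eta_2(5))\big(7\eta_2(-1)+4\sqrt2\,\eta_2(2)(1+\eta_2(-1))\big).
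\]
This equals $6\sqrt2$, $12$ or $40\pm16\sqrt2$, so it is positive.

For (ii), use the same series with $F^+-1$ in place of $F^+$. Keep the terms with $\nu_1>0=\nu_2$ and subtract those with $\nu_2>0=\nu_1$. The main terms come from $(\nu_1,\nu_2)=(2,0)$ and $(0,2)$.

For (iii) we need the integral of $F_p(AB)$ over $A\equiv B\pmod p$. The units contribute $(1+p^{-s})/(p-1)$ for every $\eta$. The pairs with $p\mid A,B$ contribute $p^{-z_1-z_2}(1+p^{1-2s})+O(p^{-3/2})$ if $p\nmid\ff$, and $O(p^{-3/2})$ if $p\mid\ff$. The unrestricted integral is $\one_{p\nmid\ff}+O(p^{-1/2})$. Inserting these in the definition of $I_p$ proves (iii).
\end{proof}

\subsection{The quadratic large sieve}\label{kernels}
The construction in this subsection is due to Jiang, Lau and Tang \cite{JLT}. We need a slight variant, written in terms of Dirichlet series, so we include the proof.

A \emph{kernel} is a real symmetric function $\cK(n_1,n_2)$ on the odd squarefree positive integers in a fixed class modulo $4$. Put $\cK(a,b)=\sum a_{n_1}\bar b_{n_2}\cK(n_1,n_2)$ and $\cK[a]=\cK(a,a)$. Write $\cK\preceq\cK'$ if $\cK[a]\le\cK'[a]$ for all $a$. Kernels are multiplied pointwise. By Schur's product theorem, $\pm\cK_i\preceq\cK_i'$ implies $\pm\cK_1\cK_2\preceq\cK_1'\cK_2'$. Also $\pm\cK\preceq\cK'$ implies $|\cK(a,b)|\le\cK'[a]+\cK'[b]$. To \emph{separate variables} is to remove a smooth weight on dyadic ranges by Mellin inversion. This twists the coefficients by $n^{it}$, with $t$ integrated against a fixed finite measure.

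Put $g=(n_1,n_2)$, $c=n_1n_2/g^2\equiv1\pmod4$ and $\cX_m=(\frac mc)$. Then
\begin{equation}\label{Xm}
\cX_m[a]=\sum_{h\mid m}\Big|\sum_na_{hn}\Big(\frac mn\Big)\Big|^2\ge\Big|\sum_na_n\Big(\frac mn\Big)\Big|^2 .
\end{equation}
Define kernels $\cA_m$ and $\cB_m$, multiplicative in $m$, by
\[
\sum_m\frac{\cA_m}{m^s}=\sigma_{1-2s}(g)\sum_m\frac{\cX_m}{m^s},\qquad\cB(s)=\sum_m\frac{\cB_m}{m^s}=\frac{\zeta(2s+1)}{\zeta(2s)}\sum_m\frac{\cA_m}{m^s}.
\]
With $x=p^{-s}$, the Euler factor of $\cB(s)$ is
\[
\cB^{(p)}=\frac{(1-x^2)(1+px^2\one_{p\mid g})}{(1-x^2/p)(1-x\cX_p)}=1+\frac{x\cX_p(1+px^2\one_{p\mid g})+x^2\cB_{p^2}}{1-x^2/p}.
\]
Here $\cB_{p^2}[a]=p^{-1}|S-pS_p|^2+2|S_p|^2$, where $S=\sum_na_n$ and $S_p=\sum_{p\mid n}a_n$. Hence $\cB_m\succeq0$ for all $m$, and $\cB_m=\cX_m$ for squarefree $m$. Since $\one_{p\mid c}[a]=2\re((S-S_p)\bar S_p)$, we also have
\begin{equation}\label{dom}
0\preceq p\one_{p\mid g}\cX_p\preceq\cB_{p^3},\qquad\pm\one_{p\mid c}\preceq3(p^{-1}+\cB_{p^2}).
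\end{equation}

Let $\xi$ denote Riemann's $\xi$-function in this paragraph. Define $W_0$ and $W$ by their Mellin transforms on $-\frac32<\re s<2$:
\[
\widetilde W_0(s)=\pi^{-s/2}\xi(2s)\xi(3-2s)\Gamma(1+\tfrac s2)\Gamma(2-s)\Gamma(s+\tfrac32),\qquad\widetilde W(s)=e^{(s-1/2)^2/8}\widetilde W_0(s).
\]
Each $\xi$-factor, $\Gamma$-factor and Gaussian is the Mellin transform of a positive function. So $W_0,W>0$, and $x^jW^{(j)}(x)\ll_j\min(x,x^{-3/2})$. The product $\widetilde W_0(s)\cB(s)$ is a positive constant times
\[
(2s-1)\Gamma(1+s)\Gamma(2-s)\xi(2s+1)\xi(3-2s)\cdot\sigma_{1-2s}(g)\pi^{-s/2}\Gamma(\tfrac s2)L\big(s,(\tfrac\cdot c)\big).
\]
Therefore
\begin{equation}\label{FE}
(n_1n_2)^{s/2}\widetilde W(s)\cB(s)\quad\text{is odd under }s\mapsto1-s.
\end{equation}
This function is holomorphic on $-1<\re s<2$ unless $n_1=n_2=n$. In that case it has simple poles at $0$ and $1$, both with residue $c_0n\sigma_{-1}(n)$, where $c_0>0$ is a constant.

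\begin{lemma}\label{QLS}
If $a$ is supported on $n\sim N$, then
\[
\sum_{m\sim M}\cB_m[a]\ll(M+N)\log\log(9N)\,\|a\|^2 .
\]
\end{lemma}

\begin{proof}
Put $t=M/N$. A contour shift using \eqref{FE} gives
\[
\sum_m\cB_mW\Big(\frac m{t\sqrt{n_1n_2}}\Big)+t\sum_m\cB_mW\Big(\frac{mt}{\sqrt{n_1n_2}}\Big)=c_0(1+t)n_1\sigma_{-1}(n_1)\one_{n_1=n_2}.
\]
With $\phi(x)=x^{-1/4}e^{-\log^2x}$ we have, up to a positive constant factor,
\[
e^{-\frac12\log^2(n_1/n_2)}W\Big(\frac x{\sqrt{n_1n_2}}\Big)=\int_0^\infty W_0(y)\phi\Big(\frac x{yn_1}\Big)\phi\Big(\frac x{yn_2}\Big)\frac{dy}y .
\]
So after multiplication by this Gaussian, every term on the left of the first identity is $\succeq0$. Keep $m\sim M$ and $y\in[1,2]$ in the first sum, and remove the positive weight $\phi(m/tyn)$ by separating variables. Finally, $\sigma_{-1}(n)\ll\log\log(9N)$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $f$ run over a basis of $S_k(qQ^2,\chi)$ as in \eqref{Pet}, and put
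\[
A_f=\sum_m\frac{\chi(m)\rho_f(m^2)}{\sqrt m}V(m),\qquad\nu_f(r)=\chi(r)\lambda_f(r^2),\qquad\cM(r)=\sum_f\nu_f(r)|A_f|^2 .
\]
By Deligne's bound, $\nu_f(p)=|\lambda_f(p)|^2-1\in[-1,3]$. The next two propositions are proved in \S4 and \S5.

\begin{prop}\label{exact}
We have
\[
\cM(r)=\cM_0(r)+\sum_{\eta\ \mathrm{admissible}}\cM_\eta(r)+O\Big((rQ)^C\big(\cL(M/q)^{3/2}+q^{-1/2}\big)\Big),
\]
where
\begin{align*}
\cM_0(r)&=\frac1{(2\pi i)^2}\iint\frac{M^\gamma G(\alpha)G(\beta)}{\alpha^2\beta^2}\zeta^{(Q)}(1+\gamma)\prod_{p\mid r}\Big(\frac{p^{-\alpha}+p^{-\beta}}{\sqrt p}+\frac1{p^{1+\gamma}}\Big)d\alpha\,d\beta,\\
\cM_\eta(r)&=\frac1{(2\pi i)^3}\iiint\frac{M^\gamma G(\alpha)G(\beta)}{\alpha^2\beta^2}H_\epsilon\prod_pI_p(\eta)\,d\alpha\,d\beta\,dv .
\end{align*}
Here $\eta(-1)=(-1)^\epsilon$, and the product is continued by \eqref{Euler}. Each integral may be taken over any lines $(\sigma)$ with $0<\sigma\le\frac34$.
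\end{prop}

\begin{prop}\label{mean}
Put $\Lambda_d(t)=|d|^{it/2}L(\frac12+it,\chi_d)$. Let $Y\ge q/2$ and $u=10+\max(0,\log(q^2/Y))$. Then for real $t$,
\[
\sum_{|d|\sim Y}\frac{|\Lambda_d(t)|^2}{\sqrt Y}\ll(1+|t|)(\log\log Y)^C\Big(\frac1{u^2}+\frac{\sqrt Y}q(\log Y)^2\min\Big(\log Y,1+\frac1{|t|}\Big)^2\Big).
\]
For $|t|\le1$ and $Y\le q^2$, the same sum with $\Lambda_d'(t)$ is $\ll\ell^C(u^{-2}+\cL^6\sqrt Y/q)$.
\end{prop}

We also need bounds for non-real characters. Let $D\ge\cL$. Let $\eta$ run over the primitive characters with $q\mid\ff$ and $\ff\le qK$ such that the conductor of $\eta^2$ is odd, squarefree, prime to $q$, at most $D$, and has at most $J$ prime factors. Then
\begin{align}
\sum_\eta|L(\tfrac12+it,\eta)|^2&\ll(1+|t|)(D\log qK)^C\big(\sqrt{qK}+K\big),\label{crude}\\
\sum_\eta|L(\tfrac12+it,\eta)|^2&\ll(1+|t|)\cL^CE^j\big(\sqrt{qK}+D^{10j}K^{1+1/j}\big)\qquad(K\le q),\label{hybrid}
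\end{align}
with $E$ as in Theorem \ref{sieve} for $X=q$. To see this, use the approximate functional equation \cite[Theorem 5.3]{IK}, which has length $(qK(1+|t|))^{1/2}$. Write its variable as $2^al^2n$ with $n$ odd and squarefree, and apply Minkowski's inequality in $a$ and $l$. For \eqref{crude}, fix the non-real local components of $\eta$ and use Lemma \ref{QLS}. For \eqref{hybrid}, note that $\eta$ is the product of $(\frac\cdot q)$, a character of conductor dividing $8$, and a member of $\Xi(K)$, and use Theorem \ref{sieve}.

\subsection{The real characters}
Put
\[
T=\cL^{99/100},\qquad Y_0=q^2e^{-T},\qquad d\Omega=\frac{d\alpha\,d\beta\,dv}{(2\pi i)^3\alpha^2\beta^2\gamma(\gamma^2-v^2)} .
\]
For $\eta=\chi_d$, let $E_p^0$ be the value of $E_p$ when $r=Q=1$, and set
\[
\Theta_d=G(\alpha)G(\beta)H_\epsilon\cdot\gamma(\gamma^2-v^2)\zeta(1+\gamma)\zeta(1+\gamma+v)\zeta(1+\gamma-v)\prod_pE_p^0 .
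\]
On the lines $(\sigma)$ we have $z_j=\frac12+it_j$ with $t_j$ real. If all primes dividing $rQ$ are large, then
\begin{equation}\label{real}
\cM_{\chi_d}(r)=\frac1{\sqrt{|d|}}\int\Big(\frac{M^2}{|d|}\Big)^{\gamma/2}\Theta_d\,\Lambda_d(t_1)\Lambda_d(t_2)\prod_{p\mid rQ}\frac{E_p}{E_p^0}\,d\Omega .
\end{equation}
By Lemmas \ref{arch} and \ref{local}, $\Theta_d$ is holomorphic and bounded near the centre, uniformly in $d$. Its value $\theta_d$ at the centre is $0$ for $d>0$, while $\theta_d>0$ and $\theta_d\asymp1$ for $d<0$. On the lines $(\sigma)$,
\[
\Theta_d\ll e^{-(|\alpha|^2+|\beta|^2)/2}(1+|v|)^{\sigma-3/2}\log^2(2+|v|).
\]
Let $\sigma\le\frac1{10}$. Proposition \ref{mean}, summed over dyadic $Y\le Y_0$, gives
\begin{gather}
\sum_{|d|\le Y_0}\frac{|\Theta_d\Lambda_d(t_1)\Lambda_d(t_2)|+L(\frac12,\chi_d)^2}{\sqrt{|d|}}\ll\frac{\ell^C}T,\label{size}\\
\sum_{|d|\le Y_0}\frac{|\Theta_d\Lambda_d(t_1)\Lambda_d(t_2)-\theta_dL(\frac12,\chi_d)^2|}{\sqrt{|d|}}\ll\frac{\ell^C}T\min(1,|\alpha|+|\beta|+|v|).\label{lip}
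\end{gather}

On the lines $(1/u)$ with $u\ge10$, we have $|\gamma|^{-1}\le u$. Each of the integrals of $|\alpha|^{-2}$, $|\beta|^{-2}$ and $|\gamma^2-v^2|^{-1}$ (over $\alpha$, $\beta$ and $v$ respectively) is $O(u)$. Inserting $\min(1,|\alpha|)$, $\min(1,|\beta|)$ or $\min(1,|v|)$ reduces the corresponding integral to $O(\log u)$; for the last, use $2|v|\le|\gamma+v|+|\gamma-v|$. Hence for $a,b\in\{0,1\}$,
\begin{equation}\label{Omega}
\int\min(1,|\alpha|+|\beta|)^a\min(1,|v|)^b\,|d\Omega|\ll u^4\Big(\frac{\log u}u\Big)^{a+b}.
\end{equation}

\subsection{Reduction to a sum of central values}
Take $Q=r=1$, $M=q$ and $G=G_0$. By \eqref{AFE}, the moment in Theorem \ref{main} is $4\cM(1)$ minus the contribution of the oldforms. For an eigenform $g$ of level one, the forms $g(z)$ and $q^{k/2}g(qz)$ are asymptotically orthogonal and have squared norms $\asymp q$. Their sums in \eqref{AFE} are $O(\cL)$ and $O(1)$ respectively. The first bound follows by Mellin inversion on $\re\alpha=1/\cL$, since $L(s,\sym g)$ is entire, and the second is trivial. So the oldforms contribute $O(\cL^2/q)$.

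The diagonal term is
\[
4\cM_0(1)=4\sum_m\frac{V(m)^2}m=\frac13\cL^3+O(\cL^2).
\]
The admissible characters are the $\chi_d$. We estimate \eqref{real} in three ranges, using Proposition \ref{mean} and $\int_{-1}^1\min(\log Y,1/|t|)\,dt\ll\log\log Y$.

For $|d|\sim Y>q^2$ take $\sigma=\frac34$. These terms contribute
\[
\ll(q^2/Y)^{1/4}(\log Y)^2(\log\log Y)^C .
\]
For $Y_0\le Y\le q^2$ take $\sigma=1/u$. By \eqref{Omega} these terms contribute $O(\ell^C(u^2+u^7e^{-u/4}\cL^2))$. The sum of both bounds over dyadic $Y$ is $O(\ell^CT^3)$.

For $|d|\le Y_0$ take $\sigma=1/\cL$. By \eqref{lip} and \eqref{Omega}, we may replace $\Theta_d\Lambda_d(t_1)\Lambda_d(t_2)$ by $\theta_dL(\frac12,\chi_d)^2$ at a total cost $O(\ell^C\cL^3/T)$. Now
\begin{equation}\label{ints}
\frac1{2\pi i}\int_{(0)}\frac{dv}{\gamma^2-v^2}=\frac1{2\gamma},\qquad\frac1{2\pi i}\int_{(\sigma)}\frac{d\alpha}{\alpha^2(\gamma-\alpha)^2}=\frac2{\gamma^3},
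\end{equation}
so $\int x^{\gamma/2}d\Omega=\frac1{384}\log^4x$ for $x\ge1$. Since $T^3=\cL^{2.97}$, Theorem \ref{main} will follow from
\begin{equation}\label{goal}
\sum_{-Y_0\le d<0}\frac{L(\frac12,\chi_d)^2}{\sqrt{|d|}}\log^4\frac{q^2}{|d|}\ll\ell^C\cL^{2.97}.
\end{equation}

\subsection{The auxiliary family}
We now take $M=qe^{-T}$, $G(\alpha)=e^{\alpha^2}$ and $Q=p_1p_2$, with $p_1<p_2<2p_1$ and $\log p_1=\cL^{1/25}+O(1)$. Put
\[
j=\lfloor\cL^{1/10}\rfloor,\qquad P=\exp(\cL^{2/3}),\qquad D=P^{6j},\qquad J=2j.
\]
Choose disjoint sets $\cP_1,\dots,\cP_j$ of primes in $(P,P^3]$ with $\frac1{2j}\le\sum_{p\in\cP_h}\frac1p\le\frac1j$. Define
\[
R(\mathbf x)=\prod_{h=1}^j\Big(10+2\sqrt j\sum_{p\in\cP_h}x_p+j\sum_{p\ne p'\in\cP_h}x_px_{p'}\Big)=\sum_rb_r\prod_{p\mid r}x_p .
\]
Here $r\le D$ is squarefree, $\omega(r)\le J$ and $0\le b_r\le(10j)^j$.

For $x_p=\nu_f(p)/\sqrt p$ we have $j\sum_{p\in\cP_h}x_p^2\le9$. So the $h$-th factor is at least $(1+\sqrt j\sum_{\cP_h}x_p)^2$, and
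\begin{equation}\label{pos}
\sum_r\frac{b_r}{\sqrt r}\cM(r)\ge0 .
\end{equation}
Let $R_w$ be the value of $R$ at $x_p=w/p$. Comparing the factors one by one gives
\begin{equation}\label{gain}
R_4\ge e^{\sqrt j/20}R_3\ge Q\cL^{3}R_3 .
\end{equation}
We insert Proposition \ref{exact} in \eqref{pos} and treat the terms in turn.

\emph{The error and diagonal terms.} Since $\log D\ll\cL^{23/30}$, the error terms contribute $O(1)$. On the lines $(1/\cL)$ we see that the diagonal contributes $O(\cL^3R_3)$.

\emph{Characters with $\ff>Y_0$.} Take $\sigma=\frac34$. By \eqref{crude}, those with $\ff\sim Y$ contribute
\[
\ll(D\log Y)^C(M^2/Y)^{3/4}(1+\sqrt Y/q).
\]
As $M^2/Y_0=e^{-T}$, the total is $O(1)$.

\emph{Non-real characters with $\ff\le Y_0$.} Take $\sigma=1/\cL$. The conductor of $\eta^2$ divides $r$ and is not $1$, so it exceeds $P$. At most $2\cL$ primes divide $\ff$. Hence Lemma \ref{local} gives, for each $\eta$,
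\[
\sum_r\frac{b_r}{\sqrt r}\prod_p|E_p|\ll(Cj)^jP^{-1/2}.
\]
The three factors at $1+\gamma$ and $1+\gamma\pm v$ in \eqref{Euler} are each $O(\cL)$. For $K\ll qe^{-T}$ we have $D^{10j}K^{1/j}\le\exp(O(\cL^{9/10}))\le\sqrt{q/K}$. Also $E^j=\exp(O(\cL^{3/5}))$. So by \eqref{hybrid} these characters contribute $\exp(O(\cL^{3/5}))P^{-1/2}\ll1$.

\emph{Real characters with $|d|\le Y_0$.} Take $\sigma=1/\cL$ and write $v=iy$. Summing \eqref{real} over $r$ produces the factor $R(\mathbf x)$ with $x_p=p^{-1/2}E_p/E_p^0$. By Lemma \ref{local}(iii),
\[
x_p=\frac{p^\alpha+p^{-\alpha}+p^\beta+p^{-\beta}}p+\varepsilon_p,\qquad\sum_p|\varepsilon_p|\ll\cL P^{-1/2}.
\]
The numerator has modulus at most $4+O(\cL^{-2/3})$, and it equals $4+O((|\alpha|+|\beta|)\log P)$. Therefore
\[
R(\mathbf x)=R_4\Big(1+O\big(\min(1,\cL^{4/5}(|\alpha|+|\beta|))\big)\Big).
\]
By Lemma \ref{local}(ii),
\[
\prod_{p\mid Q}\frac{E_p}{E_p^0}=-\frac4Q\Big(Q^{-\gamma}\sin(y\log p_1)\sin(y\log p_2)+O(p_1^{-1/2})\Big).
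\]
The product of the last two displays is $-4R_4Q^{-1}(\sin^2(y\log p_1)+O(\mathcal E))$, where
\[
\mathcal E=\min(1,|v|)\big(1+\cL^{4/5}\log p_1\cdot\min(1,|\alpha|+|\beta|)\big)+p_1^{-1/2}.
\]
By \eqref{Omega}, $\int\mathcal E\,|d\Omega|\ll\ell\cL^3$. So \eqref{size} and \eqref{lip} show that the real characters contribute
\[
-\frac{4R_4}Q\bigg(\sum_{-Y_0\le d<0}\theta_d\frac{L(\frac12,\chi_d)^2}{\sqrt{|d|}}\,\mathcal J\Big(\log\frac{M^2}{|d|}\Big)+O\Big(\frac{\ell^C\cL^3}T\Big)\bigg),
\]
where $\mathcal J(a)=\int e^{a\gamma/2}\sin^2(y\log p_1)\,d\Omega$. The $v$-integral is now $(1-p_1^{-2\gamma})/4\gamma$. By \eqref{ints}, writing $a_+=\max(a,0)$,
\[
\mathcal J(a)=\frac{a_+^4-(a-4\log p_1)_+^4}{768}\gg\frac{\log p_1}{\cL}\,a_+^4\qquad(a\le2\cL).
\]

All the other terms in \eqref{pos} are $O(\cL^3R_3)$, which is $O(R_4/Q)$ by \eqref{gain}. Since $\theta_d\gg1$ for $d<0$, the inequality \eqref{pos} forces
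\[
\sum_{-Y_0\le d<0}\frac{L(\frac12,\chi_d)^2}{\sqrt{|d|}}\Big(\log\frac{M^2}{|d|}\Big)_+^4\ll\frac{\ell^C\cL^4}{T\log p_1}\ll\ell^C\cL^{2.97}.
\]
Finally $\log(q^2/|d|)=\log(M^2/|d|)+2T$, so by \eqref{size} replacing $M$ by $q$ costs a constant factor and a term $O(\ell^CT^3)$. This proves \eqref{goal}, and with it Theorem \ref{main}.

\section{Proof of Proposition \ref{exact}}

Put $\vartheta_f(n)=\chi(n)\rho_f(n^2)$. For $p\mid r$ the Hecke relations give
\[
\nu_f(p)\vartheta_f(n)=\vartheta_f(pn)+\one_{p\mid n}\big(\vartheta_f(n)+\vartheta_f(n/p)\big).
\]
So multiplying $\sum\vartheta_f(n)n^{-1/2-\beta}$ by $\nu_f(r)$ inserts the weight
\[
\prod_{p\mid r}\big(p^{-1/2-\beta}+(1+p^{1/2+\beta})\one_{p\mid n}\big).
\]
Apply \eqref{Pet} to the product of $\bar A_f$, with variable $m$, and $\nu_f(r)A_f$, with variable $n$. The diagonal is $\cM_0(r)$.

In the remaining terms fix $c$ and $n$, and write the weights as Mellin integrals on $\re\alpha=\frac34$ and $\re\beta=\frac94$. Extend the $m$-sum evenly to $\mathbb Z$, and apply Poisson summation modulo $c$. The Fourier transform of $|x|^{-s}J_{k-1}(4\pi|x|n/c)$ at $t/c$ is $(c/n)^{1-s}\Phi_s(t/n)$. By Lemma \ref{charsum} and symmetry under $n\mapsto-n$, we obtain
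\[
\frac1{(2\pi i)^2}\iint\frac{M^\gamma G(\alpha)G(\beta)}{\alpha^2\beta^2}\cdot\frac{\pi i^{-k}}2\sum_{n\ne0}\sum_{t\in\mathbb Z}\frac{\Phi_s(t/n)}{|n|^{1+\beta-\alpha}}\prod_pf_p(t+2n,t-2n)\,d\alpha\,d\beta .
\]
The product over $p$ comes from the sum over $c\equiv0\pmod{qQ^2}$. Everything converges absolutely, because $\sum_c|\tau_c(\Delta)|c^{-5/4}\ll1$ uniformly in $\Delta$, and $\sum_t|\Phi_s(t/n)|\ll e^{C|s|}|n|$.

For $t=\pm2n$ the $c$-sum is $\sum_{qQ\mid l}\varphi(l)l^{-2s}\ll q^{-3/2}$. Moving $\beta$ to $\re\beta=\frac34+1/\cL$, we find that these terms are $O(r^C\cL(M/q)^{3/2})$.

For the other terms put $A=t+2n$ and $B=t-2n$. This is a bijection from $\mathbb Z^2$ onto the pairs with $A\equiv B\pmod4$. Mellin inversion on $\mathbb R^\times$, in the variable $A/B$, gives
\[
2\pi i^{-k}\frac{\Phi_s(t/n)}{|n|^{1+\beta-\alpha}}=\sum_{\epsilon=0,1}\frac1{2\pi i}\int_{(0)}H_\epsilon\frac{\operatorname{sgn}(AB)^\epsilon}{|A|^{z_1}|B|^{z_2}}\,dv .
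\]
The integral converges absolutely by Lemma \ref{arch}. The function being inverted is $\Phi_s(\lambda)|\lambda^2-4|^{(1+\beta-\alpha)/2}$ with $\lambda=t/n$, which tends to $0$ as $\lambda\to\infty$. So the right side vanishes for $A=B$, and we may include these pairs.

Each $f_p$ is invariant when $A$ and $B$ are multiplied by the same unit. Orthogonality of characters therefore gives
\[
\sum_{AB\ne0}\frac{\operatorname{sgn}(AB)^\epsilon}{|A|^{z_1}|B|^{z_2}}\prod_pf_p(A,B)=4\sum_{\eta(-1)=(-1)^\epsilon}\prod_pI_p(\eta).
\]
Here $s,z_1,z_2$ all have real part $\frac54$. The sum over $\eta$ converges absolutely, since $I_p\ll p^{-5/4}$ for $p\mid\ff$, $p\nmid r$.

If $q\nmid\ff$, then \eqref{Fp} gives $I_q\ll q^{-15/4}$. As $|M^\gamma|\le q^3$, these characters contribute $O((rQ)^Cq^{-3/4})$. The remaining characters are admissible, and $L(z,\eta)$ is entire for each of them. We move $\beta$ to $\re\beta=\frac34$, and then move $\alpha$ and $\beta$ together to the lines $(\sigma)$. By \eqref{Euler} no pole is crossed. The shifts are justified by Lemma \ref{arch} and the convexity bound. \qed

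\section{Proof of Proposition \ref{mean}}

\subsection{A sifted large sieve}
The following lemma is a quadratic analogue of an inequality of Bombieri and Davenport \cite{BD}. Let $\cP$ be the set of primes in $(z,Z]$, and put $\delta=\log z/\log Z$. Call an integer \emph{sifted} if it has no prime factor in $\cP$.

\begin{lemma}\label{sifted}
Let $M$ be large, $z\ge(\log M)^{30}$ and $z^2\le Z\le(M/N)^{1/8}$. Then
\[
\sumf_{m\sim M,\ m\ \mathrm{sifted}}\Big|\sumf_{n\sim N}a_n\Big(\frac mn\Big)\Big|^2\ll\delta M\log\log M\,\|a\|^2 .
\]
\end{lemma}

\begin{proof}
We may assume that $\|a\|=1$ and that $n$ lies in one class modulo $4$. Let $\lambda_e$ be Selberg's upper bound sieve weights for $\cP$, of level $Z^2$. Thus $\lambda_1=1$, $|\lambda_e|\le3^{\omega(e)}$, $\sum_{e\mid m}\lambda_e\ge0$ and $\sum\lambda_e/e\ll\delta$. Put $\mathcal Q(s)=\sum_e\lambda_e\cX_ee^{-s}$ and
\[
\cK=\frac1{2\pi i}\int_{(3/2)}\mathcal Q(s)\cB(s)\widetilde W(s)M^s\,ds=\sum_{e,m}\lambda_e\cX_e\cB_mW\Big(\frac{em}M\Big).
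\]

The terms with $(e,m)=1$ add up to $\sum_m\cB_mW(m/M)\sum_{e\mid m^*}\lambda_e$, where $m^*$ is the product of the primes dividing $m$ exactly once. By \eqref{Xm} this dominates the sum in the lemma, up to a constant.

In the other terms write $m=m_1m_2$, with $1<m_1\mid e^\infty$ and $(m_2,e)=1$. By Lemma \ref{QLS}, the $m_2$-sum is $\preceq C\log M\,(M/em_1+N)\one_{n_1=n_2}$. We multiply this by $\cX_e\cB_{m_1}\succeq0$. On the diagonal, the Euler factors show that $\sum_{m_1}\cB_{m_1}/m_1\ll(\log M)/z$ and $\sum_{m_1}\cB_{m_1}\le e^2$. So these terms are $O(M(\log M)^5/z+NZ^7)$, which is acceptable.

It remains to bound $\cK[a]$. Move the contour to $\re s=-\frac12$. The poles contribute $O((\delta M+Z^3N)\log\log M)$. By \eqref{FE}, the new integral is
\[
-\frac M{\sqrt{n_1n_2}}\cdot\frac1{2\pi i}\int_{(3/2)}\mathcal Q(1-s)\cB(s)\widetilde W(s)\Big(\frac{n_1n_2}M\Big)^sds .
\]
We have $p^s\cX_p\cB^{(p)}=\cB^{(p)}+\mathcal Z_p$, where
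\[
\mathcal Z_p=\frac{1-p^{-2s}}{1-p^{-1-2s}}\big(p^s\cX_p+p^{1-s}\one_{p\mid g}\cX_p-\one_{p\mid c}\big).
\]
Hence, with $\kappa(f)=\sum_{f\mid e}\lambda_e/e$,
\[
\mathcal Q(1-s)\cB(s)=\sum_{f\le Z^2}\kappa(f)\prod_{p\mid f}\mathcal Z_p\sum_{(l,f)=1}\frac{\cB_l}{l^s}.
\]
The term $f=1$ gives $-\kappa(1)M(n_1n_2)^{-1/2}\sum_l\cB_lW(lM/n_1n_2)$. By separation of variables and Lemma \ref{QLS}, it contributes $O(\delta M\log\log M)$.

For $f>1$ we use $\kappa(f)\ll(\log M)^33^{\omega(f)}/f$. The coefficients of the scalar factor in $\mathcal Z_p$ have absolute sum $2$. Write $f=f_1f_2f_3$ according to the three terms in $\mathcal Z_p$. By \eqref{dom}, the resulting kernel and its negative are
\[
\preceq3^{\omega(f)}\sum_{f_4f_5=f_3}f_4^{-1}\cB_m,\qquad m=f_1f_2^3f_5^2l .
\]
This kernel carries a weight $W(yM/n_1n_2)$ with $y\ge lf_2/f_1\ge m/Z^4$. Since $Z^4\le M/N$, separating variables costs a factor $O(\min(1,(N/m)^{3/2}))$. For a given $m$, the sum of $18^{\omega(f)}/(ff_4)$ over all choices with $f>1$ is at most
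\[
\prod_{p\in\cP,\ p\mid m}\Big(1+\frac{18}p\Big)\prod_{p\in\cP}\Big(1+\frac{18}{p^2}\Big)-1\ll\frac{(\log M)^{18}\log2m}z .
\]
By Lemma \ref{QLS}, the terms $f>1$ contribute $O(M(\log M)^{25}/z)$. This is acceptable.
\end{proof}

\subsection{Character sums}
Put $K=Y/q$. Let $\phi$ be a smooth function supported on $[\frac12,2]$ which gives a dyadic partition of unity. For $0\le\re w\le1$ set
\[
S_d(N,w)=\sumf_n\chi_d(n)\Big(\frac nN\Big)^{-1/2-w}\phi\Big(\frac nN\Big).
\]
Each $d$ with $|d|\sim Y$ is $\pm2^aqm$ with $a\le3$ and $m\asymp K$ odd and squarefree. So Lemma \ref{QLS} gives
\begin{equation}\label{S1}
\sum_{|d|\sim Y}|S_d(N,w)|^2\ll(NK+N^2)\log\log(9N).
\end{equation}

Now let $Y\le q^2$. Call $d$ \emph{regular} if $L(s,\chi_d)\ne0$ for $\re s\ge1-10^{-3}$, $|\im s|\le q$. Montgomery \cite[Theorem 12.2]{Mo} proved that the primitive $L$-functions of conductor at most $A$ have $O((A^2B)^{2(1-\sigma)/\sigma}\log^{14}AB)$ zeros with $\re s\ge\sigma\ge\frac45$ and $|\im s|\le B$. So only $O(q^{1/50})$ values of $d$ are irregular. For regular $d$ the explicit formula gives
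\begin{equation}\label{primes}
\sum_{x<p\le x'}\chi_d(p)p^{-iy}\ll x^{1-10^{-3}}\cL^3\qquad(x<x'\le2x\le q,\ |y|\le q^{1/4}).
\end{equation}
We claim that for $N\le q^3$ and $|\im w|\le\cL^{20}$,
\begin{equation}\label{S2}
\sum_{|d|\sim Y,\ d\ \mathrm{regular}}|S_d(N,w)|^2\ll\ell^C\Big(NK+\frac{N^2}{\log^2(2+N/K)}\Big).
\end{equation}

Take $z=\cL^{10000}$ and $Z=(N/K)^{1/10}$. By \eqref{S1} we may assume that $Z\ge z^2$. There are $O(\delta N)$ sifted integers $n\asymp N$. By the dual form of Lemma \ref{sifted} and quadratic reciprocity, they contribute $O(\ell\delta^2N^2)$, which is acceptable.

For the other $n$ we use Ramar\'e's identity, as in Matom\"aki and Radziwi\l\l\ \cite{MR}:
\[
1=\sum_{n=pm,\ p\in\cP}\frac1{1+\omega_\cP(m)},
\]
where $\omega_\cP$ counts the prime factors in $\cP$. We measure errors in the $\ell^2$-norm over $d$. By Lemma \ref{QLS}, dropping the condition $p\nmid m$ costs
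\[
\ll\ell\sum_{p\in\cP}\Big(\frac N{p^2}+\frac{\sqrt{NK}}p\Big)\ll\ell^2\Big(\frac Nz+\sqrt{NK}\Big).
\]
Then split $p$ into ranges $p\sim x$ and separate the variables $p$ and $m$. Bound the $p$-sum by \eqref{primes}. By Lemma \ref{QLS} the $m$-sum has norm $O(\ell N/x)$, since $N/x\gg K$. The total is $O(N\cL^5z^{-10^{-3}})=O(N\cL^{-5})$. This proves \eqref{S2}.

\subsection{Completion of the proof}
Let $\Gamma_d(s)$ be the gamma factor of $L(s,\chi_d)$, and put
\[
\zeta_d(w)=\big(1+\chi_d(2)2^{-1/2-w}\big)\zeta^{(d)}(1+2w)\ll|\zeta(1+2w)|\log\log Y\qquad(\re w>0).
\]
The functional equation gives
\[
\Lambda_d(t)=\sum_\pm\sum_{N\ \mathrm{dyadic}}\frac1{2\pi i}\int\zeta_d(w)\frac{S_d(N,w)}{\sqrt N}\Big(\frac{\sqrt{|d|}}N\Big)^w\frac{\Gamma_d(\frac12+w)}{\Gamma_d(\frac12+it)}\frac{e^{(w\mp it)^2}}{w\mp it}\,dw .
\]
Put $N_0=\sqrt{Y(1+|t|)}$ and $b=\log(10+N_0/N)$. Take $\re w=1/b$ for $N\le N_0$, and $\re w=1$ for $N>N_0$. By Stirling's formula, the coefficient of $S_d(N,w)/\sqrt N$ has a majorant independent of $d$, whose integral is
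\[
\ll(\log\log Y)^2\log^3(2+|t|)\min(b,1+1/|t|)\min(1,N_0/N).
\]
For $|t|\le1$, differentiation in $t$ costs one more factor $b$. We now apply Minkowski's inequality.

If $Y>q^2$ or $|t|>\cL^{10}$, then \eqref{S1} already gives the proposition. Otherwise we use \eqref{S2} for regular $d$; the ranges $N>q^3$ and $|\im w|>\cL^{20}$ are negligible by \eqref{S1}. The term $NK$ gives the second term in each bound of the proposition. The other term gives the first, because
\[
\sum_{N\ \mathrm{dyadic}}\frac{b^2\min(1,N_0/N)\sqrt N}{\log(2+N/K)}\ll\frac{\sqrt{N_0}}{\log(2+N_0/K)}\ll\frac{\sqrt{N_0}}u .
\]
For irregular $d$, Burgess's bound $L(s,\chi_d)\ll|s||d|^{3/16+\varepsilon}$ for $\re s\ge\frac12-1/\cL$ \cite{Bu} gives $\Lambda_d(t),\Lambda_d'(t)\ll Y^{1/5}$. So these $d$ contribute $O(q^{1/50}Y^{-1/10})$, which is negligible. \qed

\section{Proof of Theorem \ref{sieve}}

We use a recursion on the exponent of $K$, as in Heath-Brown \cite{HB}. The case $j=1$ follows from the classical large sieve bound $N+K^2$. Assume the theorem for $j$, and put $\theta=1+1/j$, so that $2-1/\theta=1+1/(j+1)$. Let $E'$ denote any quantity $\exp(O(\sqrt{\log X}+J\log\log X))$ whose implied constant is independent of $j$ and $C_0$. By monotonicity in $N$ and the classical large sieve, it suffices to prove the bound $E'E^jN$ when
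\begin{equation}\label{range}
D^{10j+10}K^{2-1/\theta}\le N\le K^2 .
\end{equation}

\subsection{Reductions}
Write $\xi=\psi\cdot(\frac\cdot n)$, where $\psi$ is the product of the non-real local components of $\xi$. Put each prime in a set $\mathcal R$ independently with probability $1/\log X$. For a given $\xi$, the probability that the conductor of $\psi$ is composed of primes in $\mathcal R$, while $n$ has no prime factor in $\mathcal R$, is $\gg(\log X)^{-J}$. So at the cost of a factor $E'$, we may assume this for all $\xi$, with one fixed $\mathcal R$.

At most $2^J$ characters $\psi$ have the same square. So, at the same cost, we may assume that $\psi$ lies in a set $\Psi$ of characters with distinct squares and equal parity. We may also assume that $n\sim K_0\le K$ lies in one class modulo $8$. Note that $|\Psi|\le D^2$. By duality, we must show that
\begin{equation}\label{dual}
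\sumf_{m\le N}\Big|\sum_{\psi\in\Psi}\sum_{n\sim K_0}b_\psi(n)\psi(m)\Big(\frac mn\Big)\Big|^2\le E'E^jN\qquad\text{when }\sum_\psi\|b_\psi\|^2=1 .
\end{equation}

\subsection{Poisson summation}
For $\psi_1,\psi_2\in\Psi$, let $\psi$ now denote the primitive character inducing $\psi_1\bar\psi_2$, and let $r\le D^2$ be its conductor. For each $m$, the matrix $(\psi(m))_{\psi_1,\psi_2}$ is positive semidefinite and dominates $(\psi_1(m)\bar\psi_2(m))$. To see this, group the characters by their components at the primes dividing $m$. Put $\phi(x)=e^{-\pi x^2}$. By \S\ref{kernels}, the left side of \eqref{dual} is
\[
\ll\sum_{l\le D^2}\frac{\varphi(l)}l\sum_m\phi\Big(\frac{l^2m}N\Big)\sum_{\psi_1,\psi_2}\psi(l^2m)\,\cB_m(b_{\psi_1},b_{\psi_2}).
\]
By Lemma \ref{QLS}, the terms $\psi_1=\psi_2$ are at most $E'(N+D^2K)$.

Let $\psi_1\ne\psi_2$. Then $\psi^2$ is non-principal, and the P\'olya--Vinogradov inequality gives
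\begin{equation}\label{PV}
\sum_{l\le x}\frac{\varphi(l)}l\psi^2(l)\ll\sqrt r\,\log r\,\log2x .
\end{equation}
By this and Lemma \ref{QLS}, we may extend the sum to all $l$ with total error $E'D^3(N/D^4+K)\le E'N$. The completed sum is $\sum_m\psi(m)\cA_m\phi(m/N)$.

We have $\cA_m=\sum_{h\mid g,\,h^2\mid m}h\cX_{m/h^2}$. Apply Poisson summation to the even primitive character $\psi\cdot(\frac\cdot c)$ modulo $rc$, and then replace $h$ by $g/h$. With $\varepsilon(\psi)$ the root number of $\psi$, this gives
\[
\sum_m\psi(m)\cA_m\phi\Big(\frac mN\Big)=\varepsilon(\psi)\psi(n_1n_2)\Big(\frac r{n_1n_2}\Big)\frac N{\sqrt{rn_1n_2}}\sum_m\bar\psi(m)\cB_m\phi^*\Big(\frac{mN}{rn_1n_2}\Big),
\]
where $\phi^*(x)=\sum_l\frac{\varphi(l)}l\bar\psi^2(l)\phi(l^2x)$. By \eqref{PV}, we have $x^i\phi^{*(i)}(x)\ll_i\sqrt r(\log X)^2e^{-x^2}$ in the relevant range. Since $D\ge\log X$, the terms with $m>L:=4D^3K_0^2/N$ are negligible. After separating variables, it remains to bound
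\[
E'\frac N{K_0}\sum_{\psi_1}\sum_{\psi_2}\sum_{m\le L}\cB_m\big[b_{\psi_1}\cdot\psi\cdot(\tfrac r\cdot)\big],
\]
where $b_{\psi_1}$ may have been twisted by $n^{it}$.

Fix $\psi_1$, of conductor $r_1$. By quadratic reciprocity, $\psi(n)(\frac rn)=\pm\psi_1(n)(\frac n{r_1})\psi_2'(n)$, with a sign independent of $n$. Here $\psi_2'$ is $\bar\psi_2$ times a real character whose conductor divides that of $\psi_2$. The characters $\psi_2'$ form a set $\Psi'$ with distinct squares, non-real local components, and conductors at most $D$ composed of primes in $\mathcal R$.

Put $\Delta=D^{10j+2}$. By \eqref{range}, $\Delta L^\theta\ll K_0$ and $DL\le X$. So \eqref{dual} follows from
\begin{equation}\label{claim}
\sum_{\psi\in\Psi'}\sum_{m\le L}\cB_m[a\psi]\le E'E^j(K_0+\Delta L^\theta)\|a\|^2 ,
\end{equation}
for all $a$ supported on the same integers $n$.

\subsection{Proof of \eqref{claim}}
In this subsection $m$ is squarefree and $L'\le L$. Let $m'$ be the odd part of $m$. The characters $\psi\cdot(\frac\cdot{m'})$ with $\psi\in\Psi'$ and $m'\le L'$ are distinct members of $\Xi(DL')$. Apply the induction hypothesis to each term $h$ of \eqref{Xm}, with both lengths divided by $h$. For $a$ supported on $n\le K'$ in one class modulo $8$, this gives
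\[
\mathcal T_{L'}[a]:=\sum_{\psi\in\Psi'}\sum_{m\le L'}\cX_m[a\psi]\ll E^j(K'+\Delta L'^\theta)\sum_n\sigma_{-1}(n)|a_n|^2 .
\]
Regard $\mathcal T_{L'}$ as a positive operator on sequences supported on $n\sim K_0$, and let $\Pi_h$ be the restriction to multiples of $h$. Since $\cX_m(hn_1,hn_2)=\cX_m(n_1,n_2)$,
\begin{equation}\label{PTP}
\|\Pi_h\mathcal T_{L'}\Pi_h\|\le E'E^j(K_0/h+\Delta L'^\theta).
\end{equation}

Next we show that, for $a$ supported on multiples of $f_1$,
\begin{equation}\label{hsum}
\sum_{\psi\in\Psi'}\sum_{h^2m\le L',\ (h,f_1)=1}h\,(\one_{h\mid g}\cX_m)[a\psi]\le E'E^j\Big(\frac{K_0}{f_1}+\Delta L'^\theta\Big)\|a\|^2 .
\end{equation}
Let $h\sim H$ and $\mathcal T=\mathcal T_{L'/H^2}$. The norm of $\sum_hh\,\Pi_{hf_1}\mathcal T\Pi_{hf_1}$ equals that of the block matrix with entries $\sqrt{h_1h_2}\,\mathcal T^{1/2}\Pi_{[h_1,h_2]f_1}\mathcal T^{1/2}$. By \eqref{PTP}, these entries have norm at most
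\[
E'E^j\Big(\frac{K_0}{f_1}\frac{(h_1,h_2)}{\sqrt{h_1h_2}}+\frac{\Delta L'^\theta}H\Big).
\]
The second term is acceptable, as there are $O(H)$ rows. The first is a GCD matrix of the type studied in \cite{DH}. Put $y=\sqrt{\log X}/\log\log X$. Schur's test with the weights $y^{\omega(h)}/\sqrt h$ bounds its norm by $K_0/f_1$ times
\begin{equation}\label{y}
\max_{h\le2X}(1+1/y)^{\omega(h)}\prod_{p\le2X}(1+y/p)\le E' .
\end{equation}
Summing over dyadic $H$ proves \eqref{hsum}.

Finally, the Euler product of $\cB(s)$ gives
\[
\sum_{m_0\le L}\cB_{m_0}=\sum_{l,f}\frac{\mu(f)}l\one_{f\mid c}\sum_{h^2m\le L/(fl)^2,\ (h,f)=1}h\,\one_{h\mid g}\cX_m .
\]
The condition $f\mid c$ means that $(n_1,f)=f_1$ and $(n_2,f)=f_2$ for some factorization $f=f_1f_2$. By Cauchy--Schwarz and \eqref{hsum}, the left side of \eqref{claim} is at most
\[
E'E^j(K_0+\Delta L^\theta)\Big(\sum_f\frac{\|\Pi_fa\|}{\sqrt f}\Big)^2 .
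\]
By Cauchy--Schwarz again and \eqref{y},
\[
\Big(\sum_f\frac{\|\Pi_fa\|}{\sqrt f}\Big)^2\le\sumf_{f\le2X}\frac{y^{\omega(f)}}f\sum_n|a_n|^2\Big(1+\frac1y\Big)^{\omega(n)}\le E'\|a\|^2 .
\]
This proves \eqref{claim}. Taking $C_0$ large enough that the accumulated factor $E'$ is at most $E$ completes the induction. \qed

\end{document}
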